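\documentclass{article}
\usepackage{amsmath,amssymb}
\newcommand{\cO}{{\cal O}}
\newcommand{\ch}{{\rm ch}}
\newcommand{\Ext}{{\rm Ext}}
\newcommand{\Hom}{{\rm Hom}}
\newcommand{\str}{{\rm str}}
\title{Derived categories and birational classes of symplectic varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{center}
{\bf Introduction}
\end{center}

There are two ways to compare the birational class of a variety
with trivial canonical bundle and its derived category. In one
direction, Bondal--Orlov [B-O] and Kawamata [Ka] conjecture that the
birational class determines the derived category. For symplectic
varieties this was proved for Mukai flops, and hence in dimension
four, by Namikawa [Na 1] and Kawamata [Ka]; for later cases see
[HL, M-S-Y-Z, D-W-Z]. In the other direction, Mukai's examples [Mu]
show that the derived category does not determine the birational
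class, and one asks what must be added to it. This is a problem of
Torelli type, posed in general by Lieblich and Olsson [L-O 2].

This note does not settle the first problem. It solves the second
for all projective symplectic varieties: it is enough to add the
cohomology class of a point.

By a {\em symplectic variety} we mean a smooth connected complex
projective variety of positive dimension with an everywhere
non-degenerate holomorphic 2-form. It need not be simply connected.
Write $D(X)$ for the bounded derived category of coherent sheaves.
Let $X$ be a symplectic variety of dimension $n$, let $Y$ be a smooth
projective variety, and let $\Phi: D(X)\to D(Y)$ be an exact
${\bf C}$-linear equivalence with kernel $P$. Consider the condition
$$
(*)\qquad \ch_i(\Phi(\cO_x))=0 \ \mbox{ in } H^{2i}(Y,{\bf Q})
\ \mbox{ for all } i<n.
$$
It does not depend on $x\in X$, and it says that the induced map on
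cohomology takes $H^{2n}(X)$ to $H^{2n}(Y)$. We prove the following
(Theorem (4.4)).
\vspace{0.15cm}

{\em If $(*)$ holds, then $X$ and $Y$ are birationally equivalent.
Moreover, up to sign, $P$ has the same class in $K_0(X\times Y)$ as
a sheaf whose cycle is a limit of graphs of isomorphisms between
deformations of $X$ and $Y$.}
\vspace{0.15cm}

Together with [Na 1], this shows that two symplectic 4-folds are
birationally equivalent if and only if there is an equivalence
satisfying $(*)$ (Corollary (4.5)).

For K3 surfaces the birationality follows from the Torelli theorem,
and [L-O 1] treats positive characteristic. In higher dimension this
argument breaks down. For irreducible symplectic varieties, an
equivalence satisfying $(*)$ does relate the Hodge structures on
$H^2$ (cf.\ [Ta]). But a Hodge isometry of $H^2$ does not imply
birationality [Na 2, Ma]. The Torelli theorem [Ve 2, Ma] requires a
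parallel transport operator, and a priori $X$ and $Y$ are not even
deformation equivalent. Lattice-theoretic methods such as [Bec] need
information about the deformation type, and we use none. Nor can one
read the birational map off the support of $P$. For example, the
twist [H-T] along the structure sheaf of an irreducible symplectic
variety satisfies $(*)$, but sends each point to a complex supported
on all of $X$.

Instead, we deform $X$ along a twistor line and, at the same time,
twist it by a general analytic gerbe. Then every twisted coherent
sheaf has finite support (\S 2). The only obstruction to carrying
$Y$ and $P$ along this deformation is a bivector field on $Y$, which
would make $Y$ non-commutative. By $(*)$ this obstruction is detected
by a trace (\S 1), and the trace is zero (\S 3). In \S 4 we show that
the deformed kernel is the graph of an isomorphism, and we pass to
the limit. Some consequences are given in \S 5.

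Several ideas come from earlier work. Huybrechts, Macr\`i and
Stellari deformed kernels to generic non-algebraic or twisted K3
surfaces [H-M-S 1, H-M-S 2], and Huybrechts used this to control
their classes in $K_0$ [Hu 3]. The limit of graphs is from [Hu 1].
The first order theory of deformations of kernels is due to Toda
[To]. Our trace is a component of the semiregularity map of
Buchweitz and Flenner [B-F], and Lemma (3.3) is a twisted
semiregularity theorem (cf.\ [Pr, B-L-M]), which we prove directly.
\vspace{0.12cm}

\begin{center}
{\bf \S 1.}
\end{center}

(1.1) Let $X$, $Y$ and $\Phi$ be as above, and assume $(*)$. The
kernel $P\in D(X\times Y)$ exists by [O 1]. We use the following
standard facts [Hu 2]. The variety $Y$ has dimension $n$ and trivial
canonical bundle. The kernel $P$ also defines an equivalence
$D(Y)\to D(X)$. Convolution with $P$ is an equivalence
$D(Y\times Y)\to D(X\times Y)$, which takes the structure sheaf
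$\cO_\Delta$ of the diagonal to $P$.

Denote by $P_x\in D(Y)$ and $P^y\in D(X)$ the derived restrictions
of $P$ to $\{x\}\times Y$ and $X\times\{y\}$. They are images of
skyscraper sheaves under equivalences. In particular
$$
\Ext^i(P^y,P^y)=0\quad (i<0),\qquad \Hom(P^y,P^y)={\bf C}.
$$
By $(*)$ and the Riemann--Roch theorem,
$$
1=\chi(\cO_X,\cO_x)=\chi(\Phi(\cO_X),P_x)
={\rm rank}\,\Phi(\cO_X)\cdot\int_Y\ch_n(P_x).
$$
Both factors are integers, the second being $\chi(Y,P_x)$. Hence
$\int_Y\ch_n(P_x)=\pm1$.

Put $V:=\Omega^1_Y[1]$, so that ${\rm Sym}^kV=\Omega^k_Y[k]$. For
$G\in D(Y)$ let $a_G:G\to G\otimes V$ be the Atiyah class, and let
$a^k_G:G\to G\otimes V^{\otimes k}$ be its $k$-th iterate. Put
$$
T_k(G):={\rm tr}(a_G^k)\in\Hom(\cO_Y,V^{\otimes k}).
$$
The symmetrization of $T_k(G)$ is a non-zero constant times
$\ch_k(G)\in H^k(Y,\Omega^k_Y)$.
\vspace{0.15cm}

{\bf Lemma (1.2)}. {\em We have $T_k(P_x)=0$ for $k<n$, and
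$T_n(P_x)$ is symmetric.}
\vspace{0.15cm}

{\em Proof}. Put $G=P_x$. The Atiyah class is natural, and
$a_{G\otimes V}$ is the sum of the maps induced by $a_G$ and $a_V$.
Apply naturality to the morphism $a_G$ itself. This gives the
relation (cf.\ [Kap])
$$
a^2_G-s\circ a^2_G=\pm(1\otimes a_V)\circ a_G,
$$
where $s$ interchanges the two copies of $V$. Insert it at two
adjacent places of $a_G^k$ and take the trace. We find that, for each
adjacent transposition $s_i$, the map $T_k(G)-s_iT_k(G)$ factors
through $T_{k-1}(G)$. Thus, if $T_{k-1}(G)=0$, then $T_k(G)$ is
symmetric and so is a constant times $\ch_k(G)$. Now
$T_0(G)={\rm rank}\,G=0$, and the lemma follows from $(*)$ by
induction on $k$.
\vspace{0.2cm}

(1.3) A class $\xi\in H^{2-p}(Y,\wedge^p\Theta_Y)$ defines a map
$V^{\otimes p}\to\cO_Y[2]$. Compose it with $1/p!$ times the $p$-th
iterate of the $Y$-component of the Atiyah class of $P$. This defines
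$$
\lambda:H^2(Y,\cO_Y)\oplus H^1(Y,\Theta_Y)\oplus
H^0(Y,\wedge^2\Theta_Y)\to\Ext^2(P,P).
$$
The same construction for $\cO_\Delta$ is the
Hochschild--Kostant--Rosenberg isomorphism [Ca, \S 4], and
convolution with $P$ carries it to $\lambda$. Therefore $\lambda$ is
an isomorphism.

Fix $x\in X$. For $\omega\in H^0(Y,\Omega_Y^2)$ and
$o\in\Ext^2(P,P)$, let $o_x\in\Ext^2(P_x,P_x)$ be the restriction of
$o$, and put
$$
\tau_\omega(o):=\int_Y\omega\wedge{\rm tr}(a_{P_x}^{n-2}\circ o_x).
$$
Here the trace is projected to $H^n(Y,\Omega_Y^{n-2})$.
\vspace{0.15cm}

{\bf Proposition (1.4)}. {\em The common kernel of the linear forms
$\tau_\omega$ is $\lambda(H^2(Y,\cO_Y)\oplus H^1(Y,\Theta_Y))$.}
\vspace{0.15cm}

{\em Proof}. If $o=\lambda(\xi)$ with
$\xi\in H^{2-p}(Y,\wedge^p\Theta_Y)$, the trace above is a
contraction of $T_{n-2+p}(P_x)$ with $\xi$. By (1.2) it is zero for
$p=0,1$. For $p=2$ it is a non-zero constant times the contraction of
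$\ch_n(P_x)$ with $\xi$. Since $\int_Y\ch_n(P_x)\neq0$, the number
$\tau_\omega(\lambda(\xi))$ is then a non-zero multiple of the
constant function $\langle\xi,\omega\rangle$.

By Yau's theorem $Y$ has a Ricci-flat K\"ahler metric, and by
Bochner's principle every holomorphic tensor field is parallel
(cf.\ [Be]). For $\xi\neq0$, let $\omega$ be the $(2,0)$-form dual to
$\bar\xi$ under the metric. It is parallel, hence holomorphic, and
$\langle\xi,\omega\rangle=|\xi|^2\neq0$. This proves the proposition.
\vspace{0.2cm}

\begin{center}
{\bf \S 2.}
\end{center}

In this section we construct a deformation of $X$ on which twisted
sheaves are supported at points.
\vspace{0.12cm}

(2.1) For a complex manifold $M$, let $A$ be the algebra of smooth
complex differential forms, and let $I$ be the ideal generated by the
$(1,0)$-forms. Then $dI\subset I$ and $I^{\dim M+1}=0$, and $A/I$ is
the Dolbeault complex.

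By a {\em holomorphic family} on $M$ over a disc $S\ni0$ we mean a
family of integrable Beltrami differentials
$\mu(t)=\sum\mu^i(t)\,\partial/\partial z^i\in A^{0,1}(\Theta_M)$,
smooth on $M\times S$ and holomorphic in $t$, with $\mu(0)=0$. The
ideal $I_t$ of the deformed manifold $M_t$ is generated by the forms
$dz^i+\mu^i(t)$. Substituting $-\mu^i(t)$ for $dz^i$ identifies
$A/I_t$ with the fixed algebra $A^{0,*}(M)$. The total space of the
family is $M\times S$, with the complex structure whose ideal is
generated by $I_t$ and $dt$.
\vspace{0.15cm}

(2.2) Let $b$ be a 2-form on $M$ with $db\in I$. A {\em $b$-twisted
complex} is a ${\bf Z}$-graded smooth vector bundle $E$ of finite
rank, with an operator $D$ of total degree one on $(A/I)\otimes E$
which satisfies the Leibniz rule and $D^2=b$.

Locally $b=\bar\partial c$ in $A/I$, and then $(D-c)^2=0$. Such a
flat operator is locally isomorphic to the Dolbeault operator of a
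bounded complex of holomorphic vector bundles ([Bl, \S 4],
[B-S-W, Chapter 5]). Hence its cohomology sheaves are coherent, and
restriction of $(E,D)$ to a submanifold is the derived restriction.
If $c'=c+\bar\partial f$, then multiplication by $e^f$ carries $D-c$
to $D-c'$.

Accordingly, a {\em $b$-twisted sheaf} consists of a coherent sheaf
$F_c$ for each local primitive $c$ of $b$, together with isomorphisms
$F_c\to F_{c+\bar\partial f}$ for smooth functions $f$. These
isomorphisms are required to be compatible with restriction and with
addition of functions, and to equal $e^f$ when $f$ is holomorphic.
The cohomology sheaves of a $b$-twisted complex are $b$-twisted
sheaves. Twisted sheaves have supports and pull-backs, and for $b=0$
they are ordinary coherent sheaves. If a $b$-twisted line bundle
exists, then $\exp[b]\in H^2(M,\cO_M^*)$ is trivial. In that case
$[b]\in H^2(M,\cO_M)$ comes from $H^2(M,2\pi i{\bf Z})$.

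The operator $[D,\cdot\,]$ on $(A/I)\otimes{\rm End}(E)$ has square
zero and defines an elliptic complex. We write $\Ext^i(E,E)$ for its
cohomology. Locally this complex is a fine resolution of the derived
sheaf of endomorphisms.
\vspace{0.15cm}

{\bf Lemma (2.3)}. {\em There are a holomorphic family $\mu_X(t)$ on
$X$, a closed $(0,2)$-form $\beta$ on $X$, and a sequence of non-zero
numbers $t_j\to0$, such that every $t_j\beta$-twisted sheaf on
$X_{t_j}$ has finite support.}
\vspace{0.15cm}

{\em Proof}. By Yau's theorem $X$ has a hyperk\"ahler structure [Be].
Its twistor family, restricted to a small disc around $X$, is a
holomorphic family in the sense of (2.1) (cf.\ [H-K-L-R]). Let
$\sigma_t$ be a symplectic form of $X_t$ in the complex span of the
three K\"ahler forms, depending continuously on $t$. The
$(0,2)$-part of $\bar\sigma_0$ on $X_t$ is a multiple of
$\bar\sigma_t$, and it is non-zero for small $t$.

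By Verbitsky [Ve 1], for all but countably many $t$, every closed
analytic subvariety of $X_t$ is analytic for all complex structures
of the twistor family. In particular, an irreducible subvariety $Z$
has even dimension $2l$, and $\int_Z(\sigma_t\bar\sigma_t)^l\neq0$.
Choose a sequence $t_j\to0$ of small non-zero numbers with this
property.

Fix $t=t_j$ and $u\in{\bf C}$. Suppose that the support of a
$tu\bar\sigma_0$-twisted sheaf $F$ on $X_t$ has an irreducible
component $Z$ of dimension $2l>0$. Let $\nu:\tilde Z\to X_t$ be a
resolution of $Z$, and let $r>0$ be the rank of $\nu^*F$. The double
dual of $\wedge^r\nu^*F$ is a line bundle twisted by
$rtu\,\nu^*\bar\sigma_0$. By (2.2) there is
$e\in H^2(\tilde Z,{\bf Z})$ such that $rtu\,\nu^*\bar\sigma_0$ and
$2\pi i\,e$ have the same image in $H^2(\tilde Z,\cO_{\tilde Z})$.
Pair them with the closed form
$\theta:=\sigma_t^l\bar\sigma_t^{l-1}$, which has type $(2l,2l-2)$.
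We get
$$
u\cdot rt\int_Z\bar\sigma_0\wedge\theta
=2\pi i\int_X\nu_*e\wedge\theta.
$$
The coefficient of $u$ is non-zero. Hence $u$ is determined by $j$,
$r$, $l$ and the integral cohomology classes $[Z]$ and $\nu_*e$ on
$X$. Thus only countably many $u$ occur. Take any other $u$ and put
$\beta:=u\bar\sigma_0$.
\vspace{0.2cm}

\begin{center}
{\bf \S 3.}
\end{center}

We now deform $Y$ and $P$.
\vspace{0.12cm}

{\bf Theorem (3.1)}. {\em Let $\mu_X(t)$ be a holomorphic family on
$X$ over $S$, and let $\beta$ be a closed $(0,2)$-form on $X$. After
shrinking $S$, there exist}

(1) {\em a holomorphic family $Y_t$ on $Y$,}

(2) {\em closed $(0,2)$-forms $\gamma(t)$ on $Y$, holomorphic in $t$,
with $\gamma(0)=0$, and}

(3) {\em a $(t\beta+\gamma(t))$-twisted complex ${\cal P}$ on the
total space of the family $X_t\times Y_t$, whose restriction to $t=0$
is $P$.}
\vspace{0.15cm}

The proof occupies the rest of this section. In (3.2) we solve all
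the equations except those corresponding to
$H^0(Y,\wedge^2\Theta_Y)$. We then show that the remaining equations
hold automatically.
\vspace{0.15cm}

(3.2) The deformations of $Y$ are unobstructed [Ti, Tod]. So there are
integrable Beltrami differentials $\mu_Y(s)$, holomorphic in $s$ near
$0\in H^1(Y,\Theta_Y)$, whose linear term represents $s$. We identify
$H^2(Y,\cO_Y)$ with the space of harmonic $(0,2)$-forms $\gamma$ for
a K\"ahler metric. These forms are closed.

Represent $P$ by a bounded complex $(E,d_E)$ of vector bundles on
$M:=X\times Y$. Choose Hermitian metrics, and let
$\nabla=\nabla'+\bar\partial$ be the Chern connection of $E$. The
form
$$
R:=(\nabla+d_E)^2=\nabla^2+[\nabla,d_E]
$$
has holomorphic degree one. Up to sign it represents the Atiyah
class of $P$. Put
$$
L^p:=\bigoplus_qA^{0,q}(M,{\rm End}^{p-q}(E)),\qquad
\delta:=[\bar\partial+d_E,\cdot\,].
$$
This is an elliptic complex with cohomology $\Ext^p(P,P)$.

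For $a\in L^1$ put ${\bf A}:=\nabla+d_E+a$. Put
$\mu:=\mu_X(t)+\mu_Y(s)$, and let $D$ be the reduction of ${\bf A}$
modulo the ideal defined by $\mu$. Under the identification in (2.1),
the failure of $(E,D)$ to be a twisted complex is measured by
$$
F(t,s,\gamma,a):=D^2-t\beta-\gamma
=\delta a-\mu\lrcorner R-\mu\lrcorner[\nabla',a]+a^2-t\beta-\gamma
\ \in L^2.
$$
Here $\mu\lrcorner$ denotes the substitution of $\mu^i$ for $dz^i$.
Since $\beta$ and $\gamma$ are closed, we have $[D,F]=0$.

Hodge theory gives a decomposition
$$
L^2={\rm Im}\,\delta\oplus{\cal H}'\oplus{\cal H}''
\oplus{\rm Im}\,\delta^*.
$$
Here ${\cal H}'$ consists of the harmonic representatives of
$\lambda(H^2(Y,\cO_Y)\oplus H^1(Y,\Theta_Y))$, and ${\cal H}''$ of
those of $\lambda(H^0(Y,\wedge^2\Theta_Y))$. Let $\Pi$ be the
projection to ${\rm Im}\,\delta\oplus{\cal H}'$.

Complete $L^1$ and $L^2$ in the Sobolev norms of order $m+1$ and $m$
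respectively, with $m$ large. Then $\Pi F$ is a holomorphic map of
Banach spaces. Restrict $a$ to ${\rm Im}\,\delta^*\subset L^1$. At
the origin, the derivative in $a$ is the isomorphism
$\delta:{\rm Im}\,\delta^*\to{\rm Im}\,\delta$. The harmonic part of
the derivative in $(\gamma,s)$ is, up to a sign on each summand, the
isomorphism
$$
\lambda:H^2(Y,\cO_Y)\oplus H^1(Y,\Theta_Y)\to{\cal H}'.
$$
By the implicit function theorem, there are holomorphic functions
$s(t)$, $\gamma(t)$ and $a(t)$, vanishing at $t=0$, such that
$$
\Pi F(t)=0,\qquad\mbox{where } F(t):=F(t,s(t),\gamma(t),a(t)).
$$
Let $Y_t$ be the family defined by $\mu_Y(s(t))$. Note that $F(0)=0$.
\vspace{0.15cm}

{\bf Lemma (3.3)}. {\em Suppose that $F(t)=t^kF_k+O(t^{k+1})$ with
$k\geq1$. Then $\delta F_k=0$, and $\tau_\omega([F_k])=0$ for every
$\omega\in H^0(Y,\Omega_Y^2)$.}
\vspace{0.15cm}

{\em Proof}. The first assertion is the coefficient of $t^k$ in
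$[D,F]=0$.

For the second, restrict everything to $\{x\}\times Y$, keeping the
same notation. Then $\beta$ and $\mu_X$ disappear. Let $I_t$ be the
ideal of $Y_t$. By the definition of $F$, we can write
$$
\Xi(t):={\bf A}(t)^2-\gamma(t)=R(t)+F(t),
$$
where $R(t)$ has coefficients in $I_t$ and $R(0)=R$.

By Chern--Weil theory, the supertrace $\str({\bf A}(t)^{2i})$ is a
closed $2i$-form cohomologous to $\str(\nabla^{2i})$. So it
represents a multiple of $\ch_i(P_x)$, and by $(*)$ it is exact for
$i<n$. Since $\gamma(t)$ is a closed scalar form, the binomial
formula shows that $\str(\Xi(t)^{n-1})$ is exact.

The manifolds $Y_t$ are K\"ahler for small $t$, and their Hodge
numbers are constant. Hence $\omega$ extends to a continuous family
of closed holomorphic 2-forms $\omega(t)\in I_t^2$. By Stokes'
theorem,
$$
\int_Y\omega(t)\wedge\str\bigl((R(t)+F(t))^{n-1}\bigr)=0.
$$
Expand the power. The term without $F(t)$ lies in $I_t^{n+1}=0$. The
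terms containing $F(t)$ at least twice are $O(|t|^{2k})$. Divide by
$t^k$ and let $t\to0$. Since the supertrace is cyclic, we obtain
$$
(n-1)\int_Y\omega\wedge\str(R^{n-2}F_k)=0.
$$
Up to sign, this integral is $\tau_\omega([F_k])$.
\vspace{0.2cm}

(3.4)({\em Proof of} (3.1)): Suppose that the holomorphic function
$F(t)$ is not identically zero, and let $F_k$ be its first non-zero
Taylor coefficient. Since $\delta F_k=0$ and $\Pi F_k=0$, we have
$F_k\in{\cal H}''$. By (3.3) and (1.4) we also have
$F_k\in{\cal H}'$. This is a contradiction, so $F(t)=0$.

As a section over $M\times S$, the element $a$ satisfies
$$
F=0,\qquad\delta^*a=0,\qquad\partial a/\partial\bar t=0.
$$
This first order semilinear system has injective symbol for small
$t$, so $a$ is smooth. Regard $\nabla+d_E+a$ as a superconnection on
$M\times S$. Since $a(t)$ is holomorphic in $t$, the extra term in
its square is a multiple of $dt$. For the same reason
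$d(t\beta+\gamma(t))$ is a multiple of $dt$. Reducing modulo the
ideal of the total space, we get the required twisted complex
${\cal P}$.
\vspace{0.2cm}

\begin{center}
{\bf \S 4.}
\end{center}

Apply (3.1) to the family and the form of (2.3). We shall shrink $S$
when necessary, discarding finitely many $t_j$.
\vspace{0.12cm}

(4.1) Let $P_t$ be the restriction of ${\cal P}$ to $X_t\times Y_t$.
Let $P_t^y$ be its restriction to $X_t\times\{y\}$, which is a
$t\beta$-twisted complex. The groups $\Ext^i(P_t^y,P_t^y)$ are the
cohomology of a smooth family of elliptic complexes, so their
dimensions are upper semicontinuous in $(t,y)$. By (1.1) and the
compactness of $Y$, we may assume that
$$
\Ext^i(P_t^y,P_t^y)=0\quad(i<0),\qquad
\dim\Ext^0(P_t^y,P_t^y)=1
$$
for all $t$ and $y$. Indeed, the dimension in degree zero cannot
drop, since the identity, being non-zero in cohomology at $t=0$,
stays so nearby. To see this, note that the negative cohomology
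vanishes, so the orthogonal projection onto the boundaries of degree
zero varies continuously.
\vspace{0.15cm}

{\bf Lemma (4.2)}. {\em For $t=t_j$, the complex $P_t$ is a shift of
a twisted line bundle on the graph of a holomorphic map
$g_j:Y_t\to X_t$.}
\vspace{0.15cm}

{\em Proof}. By (2.3), $P_t^y$ has finite support. Its Ext groups are
therefore the direct sums of those of its stalks. By (4.1) the
support is a single point $x(y)$. Let $K$ be the stalk there, and let
$H^p$ and $H^q$ be its lowest and highest non-zero cohomology
modules. They have finite length, so there is a non-zero map
$H^q\to H^p$ through the residue field. The composite
$$
K\to H^q[-q]\to H^p[-q]\to K[p-q]
$$
is non-zero on cohomology. By (4.1) we have $p=q$, and the map is a
multiple of the identity. Hence $P_t^y$ is a shift of the skyscraper
sheaf $\cO_{x(y)}$.

We use the following local criterion (cf.\ [Br, Lemma 4.3]). If the
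derived restriction of a bounded coherent complex to a fibre of a
smooth map is a sheaf, then along that fibre the complex is a sheaf,
flat over the base. Thus, near $(x(y),y)$, the complex $P_t$ is a
shift of a sheaf $G$ which is flat over $Y_t$ with fibres of length
one. The support of $P_t$ is compact and maps bijectively to $Y_t$.
So it is connected, and the shift is constant. Locally $G$ is cyclic,
and is free of rank one over $\cO_{Y_t}$. Hence the subspace defined
by its annihilator maps isomorphically to $Y_t$, and $G$ is a line
bundle on this subspace.
\vspace{0.2cm}

(4.3) Fix one $j$, and let $k$ be the degree in which $P_{t_j}$ has
cohomology. By the same local criterion, the twisted sheaves
${\cal H}^i({\cal P})$ with $i\neq k$ vanish along the fibre over
$t_j$. The images of their supports are therefore proper analytic
subsets of $S$. We may assume that these sheaves are supported over
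$t=0$.

Let ${\cal F}$ be the quotient of ${\cal H}^k({\cal P})$ by the
subsheaf of sections killed by a power of $t$. It is flat over $S$
along the central fibre, and we may assume that it is flat
everywhere. Its restriction to $t=t_j$ is the twisted line bundle of
(4.2). Its restriction ${\cal F}_0$ to $t=0$ is an ordinary coherent
sheaf, since the twisting form vanishes there. By GAGA, ${\cal F}_0$
is algebraic.

If a twisted sheaf $T$ is killed by a power of $t$, then its derived
restriction to $t=0$ has class zero in $K_0(X\times Y)$. Indeed,
filtering $T$ by the subsheaves $t^iT$, we may assume $tT=0$, and then
the two Tor sheaves are isomorphic. It follows that
$$
[P]=(-1)^k[{\cal F}_0]\quad\mbox{in } K_0(X\times Y).
$$

By flatness, every component of the support of ${\cal F}$ dominates
$S$. So this support has dimension $n+1$, and the support of
${\cal F}_0$ has dimension $n$. The $n$-cycle of each restriction
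${\cal F}_t$ is the intersection of the $(n+1)$-cycle of ${\cal F}$
with the fibre over $t$. Let $\Gamma$ be the $n$-cycle of
${\cal F}_0$. It is effective, and it is the limit of the graphs of
the $g_j$. In particular it is homologous to these graphs in the
smooth manifold $X\times Y$.
\vspace{0.15cm}

{\bf Theorem (4.4)}. {\em Let $X$ be a symplectic variety of
dimension $n$, and let $Y$ be a smooth projective variety. Let
$\Phi:D(X)\to D(Y)$ be an equivalence with kernel $P$ which satisfies
$(*)$. Then $X$ and $Y$ are birationally equivalent. More precisely,
there is a coherent sheaf ${\cal F}_0$ on $X\times Y$ with
$n$-dimensional support and cycle $\Gamma$, such that:}

(1) {\em $[P]=\pm[{\cal F}_0]$ in $K_0(X\times Y)$.}

(2) {\em $\Gamma$ is a limit of graphs of isomorphisms
$Y_{t_j}\cong X_{t_j}$, where $X_t$ and $Y_t$ are deformations of $X$
and $Y$ over a disc and $t_j\to0$.}

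(3) {\em $\Gamma$ is the sum of the graph of a birational map and an
effective cycle which dominates neither $X$ nor $Y$.}
\vspace{0.15cm}

{\em Proof}. Assertion (1) was proved in (4.3). It gives
$[\Gamma]=\pm\ch_n(P)$. By (1.1), the degree of $\Gamma$ over $X$ is
$\pm1$. Since $\Gamma$ is effective, this degree is $1$. Hence $g_j$
has degree one. The manifolds $X_{t_j}$ and $Y_{t_j}$ have trivial
canonical bundles, so the Jacobian of $g_j$ is constant. It is
non-zero because the degree is non-zero. Thus $g_j$ is \'etale of
degree one, which proves (2).

By (2), $\Gamma$ also has degree one over $Y$, and it induces an
isomorphism $H^n(X,{\bf Q})\to H^n(Y,{\bf Q})$. This isomorphism
preserves the Hodge structures because $\Gamma$ is algebraic. So, for
non-zero holomorphic $n$-forms $\Omega_X$ and $\Omega_Y$,
$$
\int_\Gamma p_X^*\Omega_X\wedge\overline{p_Y^*\Omega_Y}\neq0,
$$
where $p_X$ and $p_Y$ are the projections. Hence there is a component
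$Z$ of $\Gamma$ on which neither form vanishes identically. This
component dominates both $X$ and $Y$. Since $\Gamma$ is effective and
of degree one over each factor, $Z$ has multiplicity one and is
birational to both, and no other component dominates either factor.
This proves (3).
\vspace{0.15cm}

{\bf Corollary (4.5)}. {\em Two symplectic 4-folds are birationally
equivalent if and only if there is an equivalence of their derived
categories which satisfies $(*)$.}
\vspace{0.15cm}

{\em Proof}. One direction is (4.4). For the other, the equivalence
of [Na 1, Corollary (4.5)] is a composite of functors attached to
Mukai flops. Each of them sends the skyscraper sheaf of a general
point to a skyscraper sheaf, so the composite satisfies $(*)$.
\vspace{0.2cm}

\begin{center}
{\bf \S 5.}
\end{center}

Although $(*)$ concerns a single cohomology class, it controls the
action of $\Phi$ in every degree, and also its action on Chow groups.
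\vspace{0.15cm}

{\bf Theorem (5.1)}. {\em In the situation of (4.4), $X$ and $Y$ are
deformation equivalent, and the following hold.}

(1) {\em The map induced by $\Phi$ on rational cohomology preserves
the filtration by the subspaces $\bigoplus_{i\geq p}H^i$. Up to sign,
the associated graded map is a parallel transport operator. In
particular, up to sign it is a ring isomorphism which preserves the
Chern classes.}

(2) {\em The map induced by $\Phi$ on rational Chow groups preserves
the filtration by codimension, and $\Gamma$ is an isomorphism between
the rational Chow motives of $X$ and $Y$.}
\vspace{0.15cm}

{\em Proof}. The deformation equivalence is contained in (4.4),(2).
Both maps are given by the correspondence
$v(P):=\ch(P)\sqrt{{\rm td}(X\times Y)}$. By (4.4),(1), in the
rational Chow ring we have
$$
v(P)=\pm\Gamma+(\mbox{terms of codimension}>n).
$$
So both maps preserve the filtrations, and their associated graded
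maps are induced by $\pm\Gamma$. Together with (4.4),(2), this
proves (1).

The kernel $Q$ of $\Phi^{-1}$ is the transpose of $P^\vee[n]$. Since
$n$ is even, the lowest term of $v(Q)$ is the transpose
$\pm{}^t\Gamma$, with the same sign. The correspondences $v(P)$ and
$v(Q)$ are inverse to each other. Taking the terms of codimension $n$
in their composites, as in [O 2], we find that $\Gamma$ and
${}^t\Gamma$ are inverse to each other. This proves (2).
\vspace{0.15cm}

For arbitrary equivalences of smooth projective varieties, the middle
term of $v(P)$ need not be invertible, even after twisting by line
bundles [M-T-Y].

Finally, we restate (4.4) for moduli spaces. A Fourier--Mukai partner
$Y$ of $X$ parametrizes objects of $D(X)$. The next result says that
its birational class depends only on the Chern character of these
objects. No stability condition is involved.
\vspace{0.15cm}

{\bf Corollary (5.2)}. {\em Let $X$ be an irreducible symplectic
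variety. Let $Y$ and $Y'$ be smooth projective varieties with
equivalences $\Psi:D(Y)\to D(X)$ and $\Psi':D(Y')\to D(X)$. If
$\ch(\Psi(\cO_y))$ and $\ch(\Psi'(\cO_{y'}))$ are proportional in
$H^*(X,{\bf Q})$, then $Y$ and $Y'$ are birationally equivalent.}
\vspace{0.15cm}

{\em Proof}. By [H-N], a Fourier--Mukai partner of an irreducible
symplectic variety is irreducible symplectic. The equivalence
$(\Psi')^{-1}\circ\Psi$ satisfies $(*)$, so (4.4) applies.
\vspace{0.2cm}

\end{document}
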